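\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\br}{\mathbb{R}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bt}{\mathbb{T}}
\newcommand{\varep}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ip}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
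\numberwithin{equation}{section}

\begin{document}

\title{Localization of Green Functions\\ in a Spectral Gap of a Periodic Medium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Dirichlet Green function of an elliptic operator with $\varep$-periodic coefficients in a strictly convex domain, at energies $\varep^{-2}z$ with $z$ in the first Bloch gap. As $\varep\to0$ this gap fills with eigenvalues whose eigenfunctions live in the boundary layer. We prove that the Green function is nevertheless $O(\varep^\infty)$ beyond distance $\varep^{1/2-\delta}$ from the pole, and beyond distance $\varep^{1-\delta}$ for most poles, if and only if the first Bloch bundle is trivial. This covers every operator $-\mathrm{div}(A(x/\varep)\nabla)$ with smooth symmetric $A$ and an open first gap. It follows that waves in the gap stay within $\varep^{1/2-\delta}$ of their starting point for times longer than any power of $1/\varep$. The exponent $1/2$ is sharp.
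\end{abstract}

\section{Introduction}

Our subject is the Green function of a periodic elliptic operator in a bounded domain of $\br^d$, $d\ge2$, at energies so high that the wavelength is comparable with the period. The model case is $\cL_\varep=-\mathrm{div}(A(x/\varep)\nabla)$. Lower order terms cost nothing and reveal a topological obstruction, so we consider
\begin{equation}\label{operator}
\cL_\varep=-\Big(\nabla+\frac i\varep b\big(\tfrac x\varep\big)\Big)\cdot A\big(\tfrac x\varep\big)\Big(\nabla+\frac i\varep b\big(\tfrac x\varep\big)\Big)+\frac1{\varep^2}V\big(\tfrac x\varep\big),
\end{equation}
where
\begin{equation}\label{coeff}
A,\,b,\,V \text{ are real, $C^\infty$ and $\bz^d$-periodic, and } A=A^T>0 .
\end{equation}
Let $\lambda_1(k)\le\lambda_2(k)\le\cdots$ be the eigenvalues of $L=\cL_1$ on $k$-quasiperiodic functions, that is, functions with $u(y+m)=e^{ik\cdot m}u(y)$ for $m\in\bz^d$. We assume that the first gap is open:
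\begin{equation}\label{gap}
\cG=\big(\max_k\lambda_1(k),\ \min_k\lambda_2(k)\big)\neq\emptyset .
\end{equation}
The first eigenspaces then form a line bundle over $\bt^*=\br^d/2\pi\bz^d$, the first Bloch bundle. Our last condition is that
\begin{equation}\label{trivial}
\text{the first Bloch bundle is trivial.}
\end{equation}
It says that the Chern numbers of the first band vanish, and it holds automatically when $b=0$ \cite{Panati}.

Throughout, $\Omega$ is a bounded convex $C^\infty$ domain with positive principal curvatures and inner unit normal $n(x)$. We impose the Dirichlet condition and write $G_\varep(x,x';z)$ for the kernel of $(\cL_\varep-\varep^{-2}z)^{-1}$. In the whole space the corresponding kernel decays exponentially at scale $\varep$ when $z\in\cG$. In $\Omega$, however, every point of $\cG$ is a limit of eigenvalues of $\varep^2\cL_\varep$ (Lemma \ref{quasimode}), with eigenfunctions concentrated near $\partial\Omega$. The question is whether these boundary layers carry waves along $\partial\Omega$.

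Fix $\delta\in(0,1/2)$ and put $\delta_0=\delta/(8d^2)$. Call $x_*\in\partial\Omega$ \emph{nonresonant} if
\begin{equation}\label{nonres}
|l\cdot n(x_*)|\ge\varep^{\delta/2}\qquad\text{for all } l\in\bz^d \text{ with } 0<|l|\le\varep^{-\delta_0}.
\end{equation}
The Gauss map is a diffeomorphism, so the resonant points have surface measure at most $C\varep^{\delta/2-d\delta_0}\le C\varep^{\delta/4}$. For $x'\in\Omega$ choose a nearest point $x_*\in\partial\Omega$ and set
$$
r_\varep(x')=\begin{cases}\varep^{1-\delta}&\text{if $x_*$ is nonresonant},\\ \varep^{\frac12-\delta}&\text{otherwise}.\end{cases}
$$
Finally, let $I\subset\cG$ be a compact interval with nonempty interior. We prove three theorems.

\begin{thm}\label{theorem-A}
Assume \eqref{coeff}, \eqref{gap} and \eqref{trivial}, and let $M,N\ge1$. If $\varep$ is small and
\begin{equation}\label{z-condition}
\operatorname{Re}z\in I,\qquad|\operatorname{Im}z|\le\varep,\qquad \dist\big(z,\spec(\varep^2\cL_\varep)\big)\ge\varep^M,
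\end{equation}
then
\begin{equation}\label{main}
|G_\varep(x,x';z)|\le C\varep^N\qquad\text{whenever } |x-x'|\ge r_\varep(x'),
\end{equation}
where $C$ depends only on $L$, $\Omega$, $I$, $\delta$, $M$ and $N$.
\end{thm}

\begin{thm}\label{theorem-B}
Under the same assumptions, let $g_\varep\in C^\infty(\br)$ be supported in $I$ and satisfy $\|g_\varep^{(j)}\|_\infty\le C_j\varep^{-Mj}$ for all $j\ge0$. Then for every $N$ the kernel of $g_\varep(\varep^2\cL_\varep)$ is bounded by $C_N\varep^N$ on the set $|x-x'|\ge r_\varep(x')$.
\end{thm}

\begin{thm}\label{theorem-C}
{\rm(a)} If \eqref{coeff} and \eqref{gap} hold but \eqref{trivial} does not, then the conclusion of Theorem \ref{theorem-A} is false for every $\Omega$ and $I$.

{\rm(b)} There are an operator $-\mathrm{div}(A\nabla)$ satisfying \eqref{coeff}--\eqref{trivial} and an interval $I$ with the following property. For every $\Omega\subset\{x_d>0\}$ with $0\in\partial\Omega$ and every $\delta>0$, Theorems \ref{theorem-A} and \ref{theorem-B} are false with $r_\varep=\varep^{\frac12+\delta}$.
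\end{thm}

We add some comments on these statements.

\begin{remark}
No smallness, high contrast or tight-binding assumption is made beyond \eqref{gap}, and no boundary point is excluded. There are $O(\varep^{-d})$ eigenvalues near $I$, so \eqref{z-condition} holds for all real $z\in I$ outside a set of measure $O(\varep^{M-d})$. The Combes--Thomas estimate gives only the decay length $\varep^{1-M}$ for such $z$, which exceeds the size of $\Omega$. An example satisfying \eqref{gap} is given in subsection 6.2.
\end{remark}

\begin{remark}
For $g\in C_0^\infty(I)$, Theorem \ref{theorem-B} applies to $e^{-it\cL_\varep}g(\varep^2\cL_\varep)$ and, in the model case, to $e^{it\sqrt{\cL_\varep}}g(\varep^2\cL_\varep)$, uniformly for $|t|\le\varep^{-M}$. Thus every boundary point traps waves. In particular the wave equation cannot be observed, with time and constant polynomial in $1/\varep$, from any set whose closure misses a point of $\partial\Omega$ (Theorem \ref{trapping}). Theorem \ref{theorem-B} also shows that the eigenfunction of a simple eigenvalue in $I$, at distance $\ge\varep^M$ from the others, is $O(\varep^\infty)$ outside one ball of radius $\varep^{1/2-\delta}$.
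\end{remark}

\begin{remark}
The proof uses in an essential way that exactly one band lies below the gap. We do not know what happens in higher gaps.
\end{remark}

At zero energy the behavior of $G_\varep$ is well understood. Following Avellaneda and Lin \cite{AL}, Kenig, Lin and Shen \cite{KLS} expanded $G_\varep$ and its derivatives in terms of the homogenized Green function and the Dirichlet correctors. The associated boundary layers in strictly convex domains were analyzed in \cite{GM,AKMP,SZ}. One motivation for this theory was the boundary control of $\partial_t^2+\cL_\varep$, which calls for information at all frequencies. The eigenfunction estimates of \cite{KLS2} and the observability theorem of \cite{LS} rest on the homogenized operator, and they do not locate eigenfunctions with eigenvalues of order $\varep^{-2}$. In that range Allaire and Conca \cite{AC} showed that the limit spectrum consists of the Bloch bands and a boundary layer spectrum, which they described for rectangular domains.

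For Green functions in a gap in the whole space see \cite{KKR}. Surface states of a half-space with rational normal form bands and can propagate \cite{DS}. Moving the boundary or an interface drives spectrum through the gaps \cite{HK,G1}, and in the plane an irrational cut fills them \cite{G2}. Incommensurate line defects in honeycomb media are treated in \cite{AW}. The results we know for curved edges concern topologically nontrivial media, where waves do travel \cite{BBD,DZ}. Theorems \ref{theorem-A} and \ref{theorem-B} may be read as a converse of this bulk-edge correspondence. We are not aware of an earlier proof of the absence of transport along a curved boundary of a periodic medium.

The proof has three steps. As in \cite{GM}, we first treat the distance $\tau$ to the boundary as an independent variable. This produces a degenerate elliptic operator $\bL_n$ on $\br^d\times\br_+$ for each normal $n$. A Rellich identity provides a positive commutator for $\bL_n$ in the gap. We use it, in the manner of Mourre \cite{Mourre} and of radial point estimates \cite{Vasy}, to show that on Schwartz functions the range of $\bL_n-\lambda$ is complemented by the lattice translates of a single function. This holds uniformly in $n$, and no small divisors appear.

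Next we pass to the curved boundary, in the spirit of the effective Hamiltonians of \cite{GMS}. If $\rho$ is a defining function of $\Omega$, the equation reduces modulo $O(\varep^\infty)$ to a scalar equation on $\bz^d$ for an operator
\begin{equation}\label{effective}
X=X_0-\varep^{-1}\rho(\varep m),
\end{equation}
where $X_0$ is a slowly varying convolution. Finally, \eqref{effective} has the form of a nearly integrable Hamiltonian whose actions are the coordinates $x=\varep m$. The convexity of $\Omega$ becomes the convexity hypothesis in Nekhoroshev's theorem \cite{Nek}, and we adapt the normal forms and resonant clusters used for Schr\"odinger operators on tori \cite{Bourgain,BLM,BL}.

Section 2 fixes notation and reduces matters to sources near the boundary. The half-space problem is solved in Section 3. Theorems \ref{theorem-A} and \ref{theorem-B} are proved in Section 4, using a result on \eqref{effective} that is established in Section 5. Section 6 contains the proof of Theorem \ref{theorem-C}.

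\section{Preliminaries}

We work in the variable $y=x/\varep$. Let $\Omega_\varep=\varep^{-1}\Omega$ and $d_\varep(y)=\dist(y,\partial\Omega_\varep)$. Let $H$ be the Dirichlet realization of $L$ in $\Omega_\varep$, which is unitarily equivalent to $\varep^2\cL_\varep$. The kernel $G$ of $(H-z)^{-1}$ satisfies $G_\varep(x,x';z)=\varep^{2-d}G(x/\varep,x'/\varep;z)$. We write $\ip{s}=(1+|s|^2)^{1/2}$ and fix an even $\chi\in C_0^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$.

For real $\lambda$ the form of $L-\lambda$ is
$$
q(u,v)=\int \cB(y)(u,\nabla u)\cdot\overline{(v,\nabla v)}\,dy,
$$
where $\cB$ is a smooth periodic Hermitian matrix of size $1+d$ whose lower right block is $A$.

Two standard facts will be used freely. The first is the Combes--Thomas estimate. For $z$ in a compact subset of $\mathbb{C}\setminus\spec(L)$,
\begin{equation}\label{CT}
\|e^{\varpi}(L-z)^{-1}e^{-\varpi}\|_{H^{-1}\to H^1}\le C\qquad\text{if }\|\nabla\varpi\|_\infty\le c,
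\end{equation}
because conjugation changes $L:H^1\to H^{-1}$ by $O(\|\nabla\varpi\|_\infty)$. The same holds on cylinders with quasiperiodic conditions. In particular the kernel $\Gamma$ of $(L-z)^{-1}$ and its derivatives decay exponentially away from the diagonal. The second fact is elliptic regularity on unit balls up to $\partial\Omega_\varep$, which is uniform in $\varep$. For bounded $z$ it gives
\begin{equation}\label{crude}
|\partial_y^\alpha G(y,y';z)|\le C_\alpha\big(1+\|(H-z)^{-1}\|\big)\qquad\text{if }|y-y'|\ge1 .
\end{equation}

\begin{prop}\label{sources}
Let $z$ lie in a compact subset of $\mathbb{C}\setminus\spec(L)$, and suppose that $\|(H-z)^{-1}\|\le\varep^{-M}$. Let $y'\in\Omega_\varep$ and let $y_*$ be a nearest boundary point. Then
$$
G(y,y';z)=u(y)+O(e^{-c|y-y'|})\qquad\text{for }|y-y'|\ge2,
$$
where $u=(H-z)^{-1}f$, the function $f$ is supported in $\{d_\varep\le6\}$, and
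\begin{equation}\label{fu}
\begin{aligned}
|\partial^\alpha f(y)|&\le C_\alpha\varep^{-M}e^{-cd_\varep(y')}e^{-c|y-y_*|},\\
|\partial^\alpha u(y)|&\le C_\alpha\varep^{-2M}e^{-cd_\varep(y')}e^{-cd_\varep(y)} .
\end{aligned}
\end{equation}
If $d_\varep(y')\ge4$, then $|G(y,y';z)-\Gamma(y,y';z)|\le C\varep^{-2M}e^{-cd_\varep(y')}$ for all $y\in\Omega_\varep$.
\end{prop}

\begin{proof}
If $d_\varep(y')<4$, take $u=(1-\chi(|y-y'|))G(y,y';z)$. The bound for $f=(L-z)u$ follows from \eqref{crude}. If $d_\varep(y')\ge4$, take $u=G-(1-\chi(d_\varep))\Gamma$. Then $f=[L,\chi(d_\varep)]\Gamma$. On its support $|y-y'|\ge d_\varep(y')-2$ and $|y-y_*|\le2|y-y'|+2$, which gives the bound for $f$.

In both cases $\|u\|_{L^2}\le C\varep^{-2M}e^{-cd_\varep(y')}$. Apply \eqref{CT} with $\varpi=cd_\varep$ to $(1-\chi(d_\varep/7))u$, extended by zero, and use local regularity. This gives the bound for $u$, and with it the last assertion.
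\end{proof}

\section{The half-space problem}

For a vector field $n$ on $\br^d$, define an operator on functions of $(y,\tau)\in\br^d\times[0,\infty)$ by
\begin{equation}\label{lift}
\bL_n=-(\nabla_y+n\partial_\tau+ib(y))\cdot A(y)(\nabla_y+n\partial_\tau+ib(y))+V(y).
\end{equation}
If $n=\nabla h$, then $\bL_n$ commutes with multiplication by $\tau-h(y)$, and
\begin{equation}\label{restrict}
L\big\{U(y,h(y))\big\}=(\bL_nU)(y,h(y)).
\end{equation}
In this section $n\ne0$ is constant. Let $\cS$ be the Schwartz space of $\br^d\times[0,\infty)$ and $\cS_0$ the subspace of functions vanishing at $\tau=0$. Let $\mathfrak s$ be the space of rapidly decreasing sequences on $\bz^d$. Our aim is the following division theorem.

\begin{thm}\label{division}
Assume \eqref{coeff}--\eqref{trivial}, and let $n_0\neq0$ and $\lambda_0\in\cG$. There is $\varphi\in\cS$ such that, for $(n,\lambda)$ in a neighborhood of $(n_0,\lambda_0)$, the map
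$$
T_{n,\lambda}(v,a)=(\bL_n-\lambda)v+\Phi a,\qquad \Phi a=\sum_{m\in\bz^d}a_m\varphi(y-m,\tau),
$$
is an isomorphism from $\cS_0\times\mathfrak s$ onto $\cS$. Its inverse $Q_{n,\lambda}$ is smooth in $(n,\lambda)$, and each derivative of $Q_{n,\lambda}$ is an equicontinuous family.
\end{thm}

\subsection{Weighted estimates}

Let $p=(k,n,\lambda)\in\br^d\times(\br^d\setminus\{0\})\times\cG$. The constants in the next two lemmas are locally uniform in $p$. Consider $P=e^{-ik\cdot y}(\bL_n-\lambda)e^{ik\cdot y}$ on $\bt^d\times\br_+$, where $\bt^d=\br^d/\bz^d$. Put $\nu=n/|n|^2$ and use the coordinates $\theta=y-\tau\nu$ and $\tau$. Then $\nabla_y+ik+n\partial_\tau$ becomes
$$
D=\Pi\nabla_\theta+ik+n\partial_\tau,
$$
where $\Pi$ is the orthogonal projection onto $n^\perp$. The form of $P$ is $\ip{\cB\bD U,\bD Z}$, with $\bD U=(U,DU)$ and $\cB=\cB(\theta+\tau\nu)$. The one derivative that $D$ does not control is $\cA=-i\nu\cdot\nabla_\theta$. It commutes with $D$, preserves the boundary condition, and satisfies
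\begin{equation}\label{key}
[\cA,\cB]=-i\,\partial_\tau\cB .
\end{equation}
For $r\in\br$ set
$$
\|U\|_r=\|\ip{\cA}^rU\|_{L^2},\qquad \tn{U}_r=\sum_{|\alpha|\le2}\|D^\alpha U\|_r,
$$
$$
|U|_r=\|\ip{\cA}^r\partial_\tau U(\cdot,0)\|_{L^2(\bt^d)} .
$$
Let $\cH_r$ be the space with norm $\|\cdot\|_r$. Let $\cX_r$ consist of those $U$ with $\tn U_r<\infty$ and $U|_{\tau=0}=0$.

Commutators with functions of $\cA$ are estimated by expanding the coefficients in Fourier series in $\theta$. Multiplication by $e^{i\xi\cdot\theta}$ shifts $\cA$ by $\nu\cdot\xi$, and any power of $\ip\xi$ is absorbed by the decay of the Fourier coefficients.

\begin{lemma}\label{basic}
For large $\mu$ and every $r$, the map $P+\mu:\cX_r\to\cH_r$ is an isomorphism. Moreover,
\begin{equation}\label{trace-control}
\tn U_r\le C_r\big(\|PU\|_r+|U|_r\big)\qquad\text{for }U\in\cX_r .
\end{equation}
\end{lemma}

\begin{proof}
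Let $r=0$. The Lax--Milgram lemma solves $(P+\mu)U=F$ with $\bD U\in L^2$. Difference quotients in the directions of $n^\perp$ control $\Pi\nabla_\theta DU$. The equation then controls $\partial_\tau^2U$, since $An\cdot n>0$. This proves the first claim.

On $\bt^d\times\br$, in the variables $(y,\tau)$, the Fourier transform in $\tau$ turns $P$ into the Bloch fibers of $L-\lambda$ at the quasimomenta $k+sn$, $s\in\br$. Hence $P$ is invertible there, from its form domain to the dual. The extension of $U$ by zero satisfies the equation with right-hand side
$$
PU-(An\cdot n)\,\partial_\tau U(\cdot,0)\,\delta_{\tau=0}.
$$
So $\|U\|_0\le C(\|PU\|_0+|U|_0)$, and \eqref{trace-control} follows from the first claim.

For general $r$, conjugation by $\ip{\iota\cA}^r$ changes $P:\cX_0\to\cH_0$ by $O(\iota)$. Take $\iota$ small.
\end{proof}

\begin{lemma}\label{commutator}
Let $w>0$ and $g$ be real locally Lipschitz functions on $\br$ with
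$$
|w'|\le C_0\frac{w}{\ip s},\qquad|g|\le C_0\ip s w^2,\qquad|g'-w^2|\le C_0\frac{w^2}{\ip s}.
$$
If $W=w(\cA)U\in\cX_1$, then
\begin{equation}\label{comm-est}
\tn W_0\le C\big(\|w(\cA)PU\|_1+\tn W_{-1/2}\big),
\end{equation}
where $C$ depends on $w,g$ only through $C_0$. If $w=1$, the last term can be omitted.
\end{lemma}

\begin{proof}
The hypotheses give $|w(s+s')-w(s)|\le C\ip{s'}^Cw(s)\ip s^{-1}$ and
$$
|g(s+s')-g(s)-s'w(s+s')w(s)|\le C\ip{s'}^C\frac{w(s+s')\,w(s)}{\ip{s+s'}^{1/2}\ip s^{1/2}} .
$$
The first inequality implies
\begin{equation}\label{PW}
\|PW\|_0\le\|w(\cA)PU\|_0+C\tn W_{-1}.
\end{equation}
The second, together with \eqref{key}, implies
$$
\begin{aligned}
2i\operatorname{Im}\ip{PU,g(\cA)U}&=\ip{[g(\cA),\cB]\bD U,\bD U}\\
&=-i\ip{(\partial_\tau\cB)\bD W,\bD W}+O\big(\tn W_{-1/2}^2\big).
\end{aligned}
$$
The left side is bounded by $C\|w(\cA)PU\|_1\|W\|_0$. On the other hand, $\bD W=(0,n\partial_\tau W)$ at $\tau=0$, so integration by parts gives the Rellich identity
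$$
2\operatorname{Re}\ip{PW,\partial_\tau W}=\int_{\tau=0}(An\cdot n)|\partial_\tau W|^2d\theta-\ip{(\partial_\tau\cB)\bD W,\bD W}.
$$
Combining the two identities, we find
$$
|W|_0^2\le C\big(\|PW\|_0+\|w(\cA)PU\|_1\big)\tn W_0+C\tn W_{-1/2}^2 .
$$
Now \eqref{comm-est} follows from \eqref{trace-control} and \eqref{PW}. If $w=1$, take $g(s)=s$; then no error terms occur.
\end{proof}

We use two choices of weights. First take $w=\ip s^r$ and $g=\int_0^sw^2$. By induction on $r=0,\frac12,1,\dots$ we obtain
\begin{equation}\label{positive}
\tn U_r\le C_r\|PU\|_{r+1}\qquad\text{for }U\in\cX_{r+1}.
\end{equation}
Next, for $r\le-1$ and $0<\iota<1$, take $w=\ip s^r\ip{\iota s}^{-2}$. Let $g(s)=-\operatorname{sgn}(s)\int_{|s|}^\infty w^2$ for $|s|\ge1$, and let $g$ be linear on $[-1,1]$. The constant $C_0$ is independent of $\iota$. Let $\iota\to0$ and use \eqref{trace-control}. We see that if $Z\in\cX_{r-1/2}$ and $PZ\in\cH_{r+1}$, then $Z\in\cX_r$ and
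\begin{equation}\label{negative}
\tn Z_r\le C_r\big(\|PZ\|_{r+1}+|Z|_{r-1/2}\big).
\end{equation}
In particular the space
$$
\cK(p)=\Big\{Z\in\bigcup_r\cX_r:\ PZ=0\Big\}
$$
is contained in $\cX_{-1}$.

\begin{lemma}\label{compact}
Let $r\le-1$ and $p_j\to p$. Suppose that $\tn{Z_j}_r=1$ and $\|P_jZ_j\|_{r+1}\to0$, where $Z_j\in\cX_r$ and the operators and norms are those of $p_j$. Then a subsequence converges, as tempered distributions, to a nonzero element of $\cK(p)$. In particular $\dim\cK(p)<\infty$.
\end{lemma}

\begin{proof}
Along a subsequence each Fourier coefficient $\widehat Z_j(\xi,\cdot)$ converges weakly in $H^2(\br_+)$. The limit $Z$ lies in $\cK(p)$. The one-dimensional trace inequality gives
$$
\sum_\xi\ip{\nu_j\cdot\xi}^{2r}\ip{\Pi_j\xi}\,|\partial_\tau\widehat Z_j(\xi,0)|^2\le C .
$$
Since $\ip{\nu_j\cdot\xi}\ip{\Pi_j\xi}\ge c\ip\xi$, it follows that $|Z_j|_{r-1/2}\to|Z|_{r-1/2}$. By \eqref{negative} this limit is positive. For the last assertion, note that an infinite-dimensional $\cK(p)$ would contain a normalized sequence tending weakly to zero.
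\end{proof}

\subsection{The cokernel}

Let $\cS^\#$ and $\cS_0^\#$ be the analogues of $\cS$ and $\cS_0$ on $\bt^d\times[0,\infty)$. They are the same in the coordinates $(y,\tau)$ and $(\theta,\tau)$.

\begin{lemma}\label{solve}
Let $F\in\cS^\#$. The equation $PU=F$ has a solution $U\in\cS_0^\#$ if and only if $F\perp\cK(p)$. The solution is unique, and each of its seminorms is bounded by a seminorm of $F$, locally uniformly in $p$. The dimension of $\cK(p)$ does not depend on $p$.
\end{lemma}

\begin{proof}
Necessity is clear, and uniqueness in $\cX_1$ follows from \eqref{positive}. Let $\varphi_i\in\cS^\#$ be dual to a basis of $\cK(p)$, and let $r\ge1$ be an integer. Arguing by contradiction with Lemma \ref{compact}, we get
$$
\|Z\|_{-r-1}\le C\Big(\|PZ\|_{-r}+\sum_i|\ip{Z,\varphi_i}|\Big)\qquad\text{for }Z\in\cX_{-r}.
$$
The Hahn--Banach theorem yields $U\in\cH_r$ and constants $c_i$ such that
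$$
\ip{U,PZ}=\big\langle F-\textstyle\sum_ic_i\varphi_i,\,Z\big\rangle\qquad\text{for all }Z\in\cX_{-r}.
$$
Since $P+\mu$ is invertible on both $\cX_r$ and $\cX_{-r}$, we have $U\in\cX_r$ and $PU=F-\sum c_i\varphi_i$. If $F\perp\cK(p)$, pairing with $\cK(p)\subset\cX_{-1}$ shows that $c_i=0$. By uniqueness $U$ lies in every $\cX_r$, with the bounds \eqref{positive}.

Difference quotients along $n^\perp$ and Lemma \ref{basic} now bound all $\theta$-derivatives of $U$ in $\cX_0$. The equation bounds the remaining derivatives in $L^2$. To obtain decay, apply the inverse of $P$ on $\bt^d\times\br$ to $(1-\chi(\tau))U$, with the weight $(C_j+|\tau|)^j$ as in \eqref{CT}. This bounds $\ip\tau^jU$ in $L^2$ for every $j$. By interpolation $U\in\cS_0^\#$, with uniform bounds.

Finally, let $p_j\to p$. If $\dim\cK(p_j)>\dim\cK(p)$ for all $j$, there are normalized $Z_j\in\cK(p_j)$ orthogonal to all $\varphi_i$. This contradicts Lemma \ref{compact}. If $\dim\cK(p_j)<\dim\cK(p)$ for all $j$, there are unit vectors $c^j$ with $\sum_ic_i^j\varphi_i=P_jU_j$ and $U_j$ bounded in $\cS_0^\#$. In the limit a nontrivial combination of the $\varphi_i$ is orthogonal to $\cK(p)$, which is absurd. So the dimension is locally constant, and the parameter set is connected.
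\end{proof}

\begin{lemma}\label{dimension}
We have $\dim\cK(p)=1$. Let $\beta_k$ be a normalized eigenfunction for $\lambda_1(k)$. For each $\lambda\in\cG$ there is $\tau_0$ such that, for all $k$, the function $e^{-ik\cdot y}\beta_k(y)\chi(\tau/\tau_0)$ is not orthogonal to $\cK(k,e_d,\lambda)$.
\end{lemma}

\begin{proof}
Take $n=e_d$ and $k=(k',k_d)$. By an \emph{edge state with offset $s$} we mean a solution of $Lu=\lambda u$ in $\{y_d>s\}$ that vanishes at $y_d=s$, is $k'$-quasiperiodic in $y'$, and lies in $H^1$ of the half-cylinder. We extend it by zero. Then $(L-\lambda)u$ is supported on $\{y_d=s\}$, and $u$ decays exponentially by \eqref{CT}.

Multiplication by $e^{2\pi i\theta_d}$ preserves the finite-dimensional space $\cK$. So $\cK$ is annihilated by a nonzero trigonometric polynomial in $\theta_d$, and its elements are supported on finitely many sets $\{\theta_d=s_j\}$ with $s_j\in[0,1)$. They are of class $H^{-1}$ in $\theta_d$, which excludes derivatives of Dirac masses. Thus $Z=\sum_j\delta_{s_j}(\theta_d)Z_j(\theta',\tau)$, and $PZ=0$ says exactly that each
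$$
u_j(y)=e^{ik\cdot y}Z_j(y',y_d-s_j)
$$
is an edge state with offset $s_j$.

\emph{Upper bound.} Any two edge states $u,\tilde u$ satisfy $q(u,\tilde u)=0$ on the cylinder. Indeed, the one with the larger offset is a test function for the equation of the other. Put $u=\sum u_j$ and
$$
w=\sum_{l\in\bz}e^{ik_dl}u(\cdot-le_d).
$$
Then $w$ is $k$-quasiperiodic, and $q(w,w)=0$ on a period cell. Since $\lambda<\lambda_2(k)$, the form $q$ is coercive on the orthogonal complement of $\beta_k$. Therefore
\begin{equation}\label{neutral}
\|w\|_{H^1}\le C|\ip{w,\beta_k}| .
\end{equation}
If $w=0$, then each $(L-\lambda)u_j$ vanishes, because the offsets are distinct modulo $1$. In that case $Z=0$. So $Z\mapsto\ip{w,\beta_k}$ is injective and $\dim\cK\le1$.

\emph{Lower bound.} Consider $L$ on $\bt^{d-1}\times(0,\ell)$ with Dirichlet conditions. Its eigenvalues are continuous in $\ell$. The number of them below $\lambda$ tends to infinity with $\ell$, since $L$ has essential spectrum below $\lambda$ on $\bt^{d-1}\times\br$. Hence $\lambda$ is an eigenvalue for a sequence $\ell_j\to\infty$. By \eqref{CT} the normalized eigenfunctions decay exponentially away from the two ends. After integer translations, a subsequence converges at one of the ends to a nonzero edge state. Thus $\cK(0,n,\lambda)\ne0$ for $n=e_d$ or for $n=-e_d$. By Lemma \ref{solve}, $\dim\cK=1$ everywhere.

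\emph{The test function.} A nonzero $Z\in\cK(k,e_d,\lambda)$ now corresponds to a single edge state $u$, with offset $s\in[0,1)$. Near $y_d=s$ we have $(L-\lambda)u=(L-\lambda)w$. So \eqref{CT} and \eqref{neutral} give $\|e^{cy_d}u\|_{L^2}\le C|\ip{w,\beta_k}|$, uniformly in $k$. The pairing of $Z$ with the function in the statement equals
$$
\int u\,\overline{\beta_k}\,\chi\big((y_d-s)/\tau_0\big)\,dy=\ip{w,\beta_k}\big(1+O(e^{-c\tau_0})\big),
$$
where the integral is over the cylinder. This is nonzero for large $\tau_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{division}]
Suppose that $\phi\in\cS^\#$ is not orthogonal to $\cK(p_0)$. By Lemma \ref{compact}, $|\ip{\phi,Z}|\ge c\tn Z_{-1}$ for $Z\in\cK(p)$ and $p$ near $p_0$. By Lemmas \ref{solve} and \ref{dimension}, the map $T_p(U,c)=PU+c\phi$ is a bijection from $\cS_0^\#\times\mathbb C$ onto $\cS^\#$, and the inverses are equicontinuous. In the variables $(y,\tau)$ the operator $T_p$ is polynomial in $p$. The identity
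$$
T_p^{-1}-T_{p'}^{-1}=T_p^{-1}(T_{p'}-T_p)T_{p'}^{-1}
$$
shows that $T_p^{-1}$ is smooth in $p$, with equicontinuous derivatives. The same is true if $\phi$ depends smoothly on $k$.

Multiply by $e^{ik\cdot y}$ to return to $k$-quasiperiodic functions. The functionals that vanish on the range of $\bL_n-\lambda_0$ form a line, which depends only on $n$ and on $k\in\bt^*$. The second component of $T_p^{-1}$ is a smooth local section, so we have a line bundle over $\bt^*\times(\br^d\setminus\{0\})$. By \eqref{trivial} we may choose $\beta_k$ smooth and periodic in $k$. Evaluation on $\beta_k\chi(\tau/\tau_0)$ then trivializes the bundle over $\bt^*\times\{e_d\}$. By homotopy it is trivial over $\bt^*\times\{n_0\}$.

Choose a nonvanishing section there. A partition of unity in $k$ gives a smooth family of $k$-quasiperiodic functions $\varphi_k$, $k\in\bt^*$, on which this section equals $1$. By compactness of $\bt^*$, the first paragraph applies to $\phi=e^{-ik\cdot y}\varphi_k$ for all $k$ and all $(n,\lambda)$ near $(n_0,\lambda_0)$.

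The Floquet transform $F\mapsto\sum_me^{ik\cdot m}F(y-m,\tau)$ is an isomorphism from $\cS$ onto the smooth families of quasiperiodic Schwartz functions. Let $\varphi$ correspond to $(\varphi_k)$. Then $\Phi a$ corresponds to $\big(\sum_ma_me^{-ik\cdot m}\big)\varphi_k$, and the theorem follows.
\end{proof}

\section{Localization of Green functions}

Fix $x_0\in\partial\Omega$ and $\lambda_0\in I$. Near $x_0$ we may write $\Omega=\{\rho>0\}$ with $\nabla^2\rho\le-c$ and $n_0=\nabla\rho(x_0)\ne0$. For instance, take $\rho=\rho_1-\rho_1^2$, where $\rho_1$ is the height above $\partial\Omega$ in the direction $n(x_0)$.

For small $r>0$, keep $\rho$ unchanged on $B(x_0,8r)$ and glue it to its linearization outside $B(x_0,16r)$. Then $|\nabla\rho-n_0|\le Cr$ on $\br^d$, and all derivatives of $\nabla\rho$ are bounded. We choose $r$ so small that $n_0\cdot\nabla\rho\ge c$ and that Theorem \ref{division} applies for $|n-n_0|\le Cr$, $|\lambda-\lambda_0|\le r$.

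By compactness, it suffices to prove \eqref{main} when $x_*\in B(x_0,r)$ and $\lambda=\operatorname{Re}z$ satisfies $|\lambda-\lambda_0|<r$. Set
$$
y_*=x_*/\varep,\qquad R=r_\varep(x')/\varep,\qquad h(y)=\varep^{-1}\rho(\varep y),\qquad \st=\tau-h(y),
$$
and
$$
T(v,a)=(\bL_{\nabla h}-z)v+\Phi a .
$$
All estimates below are uniform in $\varep$, $z$ and $x_*$.

\subsection{Reduction to the lattice}

Call a weight $w>0$ on $\br^d$ \emph{$j$-tempered} if $w(y)\le(1+|y-y'|)^jw(y')$ for all $y,y'$. For functions and sequences put
$$
\|F\|_{j,w}=\max_{|\alpha|\le j}\,\sup_{y,\tau}\,w(y)\ip\tau^j|\partial^\alpha F|,\qquad\|a\|_{j,w}=\sup_mw(m)|a_m| .
$$
For pairs we add the two norms. A family of operators $S$ is \emph{local of size $\mu$} if for each $j$ there are $j'$ and $C$ such that $\|SF\|_{j,w}\le C\mu\|F\|_{j',w}$ for all $j$-tempered $w$. Sizes multiply under composition, and $T$ is local of size $1$.

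We write $F=O(\varep^p)$ if $\|F\|_{j,w}\le C_j\varep^p$ for all $j$, with $w=(1+\varep|y-y_*|)^j$. Since $h(y_*)=0$, multiplication by $h$ or by $\st$ turns $O(\varep^p)$ into $O(\varep^{p-1})$.

We say that $F$ is \emph{concentrated on} a set $\mathcal O\subset B(y_*,C/\varep)$ if there is $M_0$ such that $\|F\|_{j,w}\le C_j\varep^{-M_0}$ for all $j$, with $w=(1+\dist(y,\mathcal O))^j$. Local operators whose size is a power of $\varep$ preserve this property. Such an $F$ is $O(\varep^\infty)$ at distance $\varep^{-c}$ from $\mathcal O$, for any $c>0$.

\begin{lemma}\label{parametrix}
For each $J$ there is $Q^J:\cS\to\cS_0\times\mathfrak s$, local of size $1$, such that $TQ^J-\mathrm{Id}$ and $Q^JT-\mathrm{Id}$ are local of size $\varep^J$.
\end{lemma}

\begin{proof}
Let $\chi_m=\chi_0(y-m)$, $m\in\bz^d$, be a smooth partition of unity with compact supports. Let $T_m$ and $Q_m$ be the operators of Theorem \ref{division} for $n=\nabla\rho(\varep m)$. They commute with lattice translations. Put $Q=\sum_mQ_m\chi_m$.

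The translate of $\chi_mF$ to the origin has Schwartz seminorms at most $C\|F\|_{j',w}/w(m)$. By equicontinuity, $Q_m\chi_mF$ obeys bounds of the same kind, and so it decays rapidly away from $m$. Summing over $m$, we see that $Q$ is local of size $1$.

The coefficients of $T-T_m$ and their derivatives are $O(\varep\ip{y-m})$; here we use $|\operatorname{Im}z|\le\varep$. Hence
$$
E_1=\mathrm{Id}-TQ=\sum_m(T_m-T)Q_m\chi_m
$$
is local of size $\varep$. Next split a pair $(v,a)$ into the pieces $Y_l=(\chi_lv,a_l\delta_l)$. Then
$$
QTY_l-Y_l=Q(T-T_l)Y_l+\sum_m(Q_m-Q_l)\chi_mT_lY_l .
$$
Since $Q_m-Q_l=O(\varep|m-l|)$, the operator $E_2=\mathrm{Id}-QT$ is also local of size $\varep$. Let $Q^J=Q\sum_{j<J}E_1^j$. Then $TQ^J=\mathrm{Id}-E_1^J$. As $E_1T=TE_2$, we also have $Q^JT=\mathrm{Id}-E_2^J$.
\end{proof}

The effective operator describes multiplication by $\st$ modulo the range of $\bL_{\nabla h}-z$. On sequences, $h$ denotes multiplication by $h(m)$.

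\begin{lemma}\label{effective-lemma}
For each $J$ there are operators $\cV:\mathfrak s\to\cS_0$ and $X_0:\mathfrak s\to\mathfrak s$, local of size $1$, such that, with $X=X_0-h$,
\begin{equation}\label{intertwine}
c\mapsto\st\,\Phi c-T(\cV c,Xc)\quad\text{is local of size }\varep^J .
\end{equation}
The matrix of $X_0$ has the form $X_0(m+l,m)=\xi_l(\varep m)$, where
\begin{equation}\label{symbol}
|\partial_x^\alpha\xi_l(x)|\le C_{\alpha,j}\ip l^{-j}\qquad\text{for }x\in\br^d,\ l\in\bz^d .
\end{equation}
\end{lemma}

\begin{proof}
We have $\st\,\Phi c=\Psi c-\Phi(hc)$, where
$$
\Psi c=\sum_mc_m\big(\tau-h(y)+h(m)\big)\varphi(y-m,\tau).
$$
The operator $\Psi$ is local of size $1$. Define $(\cV c,X_0c)=Q^J\Psi c$. Then \eqref{intertwine} follows from Lemma \ref{parametrix}.

Now repeat the whole construction with $\rho(x+\cdot)$ in place of $\rho$. Let $(\xi_l(x))_l$ be the sequence component of the resulting $Q^J\Psi\delta_0$. Translation by $m$ shows that $\xi_l(\varep m)=X_0(m+l,m)$. The operators $T$ and $Q$ depend on $x$ only through $\nabla\rho(x+\varep\,\cdot)$, so their $x$-derivatives are local of size $1$. The same then holds for $Q^J$. Finally, the $x$-derivatives of
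$$
\Psi\delta_0=\Big(\tau-\int_0^1y\cdot\nabla\rho(x+s\varep y)\,ds\Big)\varphi
$$
are bounded in $\cS$. This proves \eqref{symbol}.
\end{proof}

The next proposition is proved in Section 5.

\begin{prop}\label{cutoff}
There is an operator $\Theta$ on sequences, local of size $1$, with the following properties.
\begin{enumerate}
\item[\rm(i)] $[X,\Theta]$ is local of size $\varep^J$.
\item[\rm(ii)] If $a$ is concentrated on $\{y_*\}$, then $\Theta a=a+O(\varep^\infty)$. If $a$ is concentrated on $\{3r\le|\varep y-x_0|\le4r\}$, then $\Theta a=O(\varep^\infty)$.
\item[\rm(iii)] If $c=O(\varep^{-M_0})$ for some $M_0$, then $\Theta c$ is concentrated on $B(y_*,R/4)$.
\end{enumerate}
\end{prop}

\subsection{Off-diagonal estimates}

\begin{proof}[Proof of Theorem \ref{theorem-A}]
Let $y'=x'/\varep$, and let $u,f$ be as in Proposition \ref{sources}. If $d_\varep(y')\ge R/2$, then $u$ is $O(\varep^\infty)$ by \eqref{fu} and we are done. Otherwise $B(y_*,R/2)\subset B(y',R)$, and it suffices to show that
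\begin{equation}\label{goal}
|u|\le C_N\varep^N\qquad\text{outside }B(y_*,R/2).
\end{equation}

\emph{Step 1: lifting.} Let $\eta$ be a smooth function of $\varep y$, equal to $1$ for $\varep y\in B(x_0,3r)$ and supported where $\varep y\in B(x_0,4r)$. In $\{h>0\}$ we have
$$
(L-z)(\eta u)=\eta f+f_1,\qquad f_1=[L,\eta]u .
$$
Define $s=s(y,\tau)$ by $h(y+sn_0)=\tau$. Since $n_0\cdot\nabla h\ge c$, we have $|s|\le C|\st|$, and the derivatives of $s$ of positive order are bounded. For a function $v$ on $\{h\ge0\}$ put
$$
\cI v(y,\tau)=\chi(\st)\,v(y+sn_0).
$$
Then $\cI v=v$ on $\{\st=0\}$, and $\cI(\eta u)\in\cS_0$.

On the support of $\eta$ we have $h\le Cd_\varep$. So by \eqref{fu} the lifts of $\eta u$, $\eta f$ and $f_1$ are $O(\varep^{-2M})$. Moreover, $\cI(\eta f)$ is concentrated on $\{y_*\}$, and $\cI f_1$ is concentrated on $\{3r\le|\varep y-x_0|\le4r\}$.

By \eqref{restrict}, the function $F_1=(\bL_{\nabla h}-z)\cI(\eta u)-\cI(\eta f)-\cI f_1$ vanishes on $\{\st=0\}$. It is supported in $\{|\st|\le2\}$. Therefore $F_1=\st F$, where
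$$
F=-\frac{\int_0^1n_0\cdot\nabla_yF_1(y+s'sn_0,\tau)\,ds'}{\int_0^1n_0\cdot\nabla h(y+s'sn_0)\,ds'}=O(\varep^{-2M}).
$$

\emph{Step 2: the lattice equation.} Fix a large $J$ and put $p=J-2M-1$. Let
$$
(v,c)=Q^JF,\qquad(v_0,a)=Q^J\cI(\eta f),\qquad(v_1,a_1)=Q^J\cI f_1 .
$$
All of these are $O(\varep^{-2M})$. Since $\st$ commutes with $\bL_{\nabla h}$, Lemmas \ref{parametrix} and \ref{effective-lemma} give $\st F=T(\st v+\cV c,Xc)+O(\varep^p)$. Thus
$$
T\big(\cI(\eta u)-\st v-\cV c,\,-Xc\big)=\cI(\eta f)+\cI f_1+O(\varep^p).
$$
The argument of $T$ is $O(\varep^{-2M-1})$. Applying $Q^J$ and taking the sequence component, we obtain
$$
Xc=-a-a_1+O(\varep^p).
$$
Now apply $\Theta$. By parts (i) and (ii) of Proposition \ref{cutoff},
\begin{equation}\label{cut-eq}
X\Theta c=-a+O(\varep^p).
\end{equation}

\emph{Step 3: a localized approximate solution.} Let $U=v_0+\cV\Theta c\in\cS_0$. By part (iii), $U$ is concentrated on $B(y_*,R/4)$. We have
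$$
T(v_0,a)=\cI(\eta f)+O(\varep^p),\qquad T(\cV\Theta c,X\Theta c)=\st\,\Phi\Theta c+O(\varep^p).
$$
Adding these and using \eqref{cut-eq}, we get
$$
(\bL_{\nabla h}-z)U=\cI(\eta f)+\st\,\Phi\Theta c+O(\varep^p).
$$
Put $\tilde u(y)=\eta\,U(y,h(y))$ for $y\in\Omega_\varep$. This function vanishes on $\partial\Omega_\varep$. Outside $B(y_*,R/2)$ it is $O(\varep^\infty)$, and so are its derivatives. By \eqref{restrict}, $(L-z)(u-\tilde u)$ is bounded by $C\varep^p$ in $\Omega_\varep$. Hence \eqref{z-condition} and local regularity give $|u-\tilde u|\le C\varep^{p-M-d/2}$. As $J$ is arbitrary, \eqref{goal} follows.
\end{proof}

\subsection{Applications to wave propagation}

\begin{proof}[Proof of Theorem \ref{theorem-B}]
Fix $J\ge1$ and let
$$
\tilde g(\lambda+i\mu)=\chi(2\varep^{-M}\mu)\sum_{j=0}^Jg_\varep^{(j)}(\lambda)\frac{(i\mu)^j}{j!}.
$$
This function is supported in $I\times[-\varep^M,\varep^M]$, and $|\bar\partial\tilde g|\le C\varep^{-M}(\varep^{-M}|\mu|)^J$. The Helffer--Sj\"ostrand formula \cite[Chapter 8]{DiS} reads
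$$
g_\varep(H)=\frac1\pi\int\bar\partial\tilde g(z)\,(H-z)^{-1}d\lambda\,d\mu,\qquad z=\lambda+i\mu .
$$
By \eqref{crude}, the region $|\mu|\le\varep^{M+1}$ contributes at most $C\varep^{J-M}$ to the kernel when $|y-y'|\ge1$. On the remaining region Theorem \ref{theorem-A} applies with $M+1$ in place of $M$.
\end{proof}

The next lemma shows that the gap is filled, and that this happens near every boundary point.

\begin{lemma}\label{quasimode}
Let $\lambda\in\cG$ and $\alpha>0$, and let $\mathcal U$ be an open set meeting $\partial\Omega$. For all small $\varep$ there is $v$ in the domain of $H$, supported in a ball of bounded radius inside $\varep^{-1}\mathcal U$, with $\|v\|_{L^2}=1$ and $\|(H-\lambda)v\|_{L^2}\le\alpha$.
\end{lemma}

\begin{proof}
Some point $x_0\in\mathcal U\cap\partial\Omega$ has a rational normal. A change of variables in $GL_d(\bz)$ preserves our hypotheses, so we may assume $n(x_0)=e_d$. By Lemma \ref{dimension} there is an edge state with some offset $s$. Cutting it off at a large distance gives a normalized, smooth, compactly supported $v_0$ on $\{y_d\ge s\}$ that vanishes at $y_d=s$ and satisfies $\|(L-\lambda)v_0\|\le\alpha/2$.

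By strict convexity there is a boundary point within $C\sqrt\varep$ of $x_0$ at which $x_d/\varep\in s+\bz$. Move a lattice point next to its image in $\partial\Omega_\varep$ to the origin, so that this image has height $s$. On bounded sets $\partial\Omega_\varep$ is then a graph $y_d=s+\psi_\varep(y')$, with $\psi_\varep\to0$ in $C^2$. Take $v(y)=v_0(y',y_d-\psi_\varep(y'))$.
\end{proof}

\begin{thm}\label{trapping}
Let $\cL_\varep=-\mathrm{div}(A(x/\varep)\nabla)$ satisfy \eqref{coeff} and \eqref{gap}, and let $\mathcal U$ be an open set meeting $\partial\Omega$. For all small $\varep$ there is a solution of $\partial_t^2u+\cL_\varep u=0$ with zero Dirichlet data and unit energy, composed of eigenfunctions with eigenvalues in $\varep^{-2}I$, such that for all $M,N$
$$
|u|+|\partial_tu|+|\nabla u|\le C_{M,N}\,\varep^N\qquad\text{on }(\overline\Omega\setminus\mathcal U)\times[-\varep^{-M},\varep^{-M}].
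$$
\end{thm}

\begin{proof}
Choose $g\in C_0^\infty(I)$ equal to $1$ on some interval $[\lambda-2\alpha,\lambda+2\alpha]$. Take $v$ from Lemma \ref{quasimode}, for an open set compactly contained in $\mathcal U$. Then $\|g(H)v\|\ge1/2$. Rescale and normalize $e^{it\sqrt H/\varep}g(H)v$. Theorem \ref{theorem-B} bounds $u$, $\partial_tu$ and $\cL_\varep u$ away from the support of $v$. Local regularity then bounds $\nabla u$.
\end{proof}

\section{A normal form for the lattice operator}

Here we prove Proposition \ref{cutoff}. Let $K=\varep^{-\delta_0}$. We use a resonance width $\gamma$ and a smoothness scale $\sigma$, defined by
$$
\begin{cases}
\gamma=\sigma=\varep^{\frac12-\delta_0}&\text{if $x_*$ is resonant},\\
\gamma=\varep^{\frac\delta2+2\delta_0},\quad\sigma=\varep^{1-\frac{3\delta}4}&\text{if $x_*$ is nonresonant}.
\end{cases}
$$
In both cases $\varep K\le\sigma\le\gamma\le1$ and $\kappa:=\varep/(\gamma\sigma)\le\varep^{\delta_0}$.

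Let $\fS(\mu)$ be the class of symbols $S=(s_l(x))$ with
$$
|\partial_x^\alpha s_l(x)|\le C_{\alpha,j}\,\mu\,\sigma^{-|\alpha|}\ip l^{-j}\qquad\text{for all }\alpha,j .
$$
Such a symbol defines the matrix $S(m+l,m)=s_l(\varep m)$, which is local of size $\mu$. A function of $x$ is regarded as a symbol supported at $l=0$. By \eqref{symbol}, $X_0\in\fS(1)$. Matrix multiplication corresponds to
$$
(SS')_l(x)=\sum_{l'+l''=l}s_{l'}(x+\varep l'')\,s'_{l''}(x).
$$
The symbols are scalar, so the terms without the shift $\varep l''$ cancel in a commutator. This is where we use that $\dim\cK=1$. It gives
\begin{equation}\label{calculus}
[\fS(\mu),\fS(\mu')]\subset\fS(\mu\mu'\varep/\sigma).
\end{equation}
We also have
$$
[h,S]_l=\omega_ls_l,\qquad\omega_l(x)=\frac{\rho(x+\varep l)-\rho(x)}\varep=l\cdot\nabla\rho(x)+O(\varep|l|^2),
$$
and $|\partial^\alpha\omega_l|\le C_\alpha|l|$. Fix $J'$ with $\delta_0J'\ge J$, and write
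$$
\mathrm{Ad}(W)Y=\sum_{j=0}^{J'}\frac1{j!}(\operatorname{ad}W)^jY,\qquad(\operatorname{ad}W)Y=[W,Y].
$$

\begin{lemma}\label{normal}
There are $W\in\fS(1/\gamma)$ with $[h,W]\in\fS(1)$, and $Z\in\fS(1)$ with $z_l(x)=0$ for $|\omega_l(x)|>2\gamma$, such that
$$
\mathrm{Ad}(W)X=-h+Z+S,\qquad S\in\fS(\kappa^{J'}).
$$
\end{lemma}

\begin{proof}
We prove this with $S\in\fS(\kappa^i)$ by induction on $i$. For $i=0$ take $W=Z=0$ and $S=X_0$. Given $W,Z,S$, define $W'$ by
$$
w'_l=-\frac{1-\chi(\omega_l/\gamma)}{\omega_l}\,s_l .
$$
Then $W'\in\fS(\kappa^i/\gamma)$ and $[h,W']\in\fS(\kappa^i)$. The symbol of $S+[h,W']$ is $\chi(\omega_l/\gamma)s_l$, and we add it to $Z$.

The difference $\mathrm{Ad}(W+W')X-\mathrm{Ad}(W)X-[h,W']$ is a sum of iterated commutators. Each of them contains $W'$, and contains either $X_0$ or a second factor $W$ or $W'$. By \eqref{calculus} they all lie in $\fS(\kappa^{i+1})$.
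\end{proof}

Choose $C_1$ so that
\begin{equation}\label{C1}
|\omega_l(x)|\le2\gamma,\quad|l|\le K,\quad|x'-x|\le\sigma\quad\Longrightarrow\quad|\omega_l(x')|<C_1K\gamma .
\end{equation}
A \emph{step} is a move from $x$ to $x+\varep l$ with $l\in\bz^d$, $0<|l|\le K$ and $|\omega_l(x)|<C_1K\gamma$. Steps are reversible, since $\omega_{-l}(x+\varep l)=-\omega_l(x)$. A \emph{chain} is a finite sequence of consecutive steps. The next lemma is the only place in the proof of Theorem \ref{theorem-A} where convexity is needed.

\begin{lemma}\label{chains}
Every chain contained in $B(x_0,8r)$ has diameter at most $CK^{d(d+1)/2}\gamma$.
\end{lemma}

\begin{proof}
Let $\Delta_j$ be the supremum of the diameters of those chains in $B(x_0,8r)$ whose vectors $l$ span a space of dimension at most $j$. Then $\Delta_0=0$. Consider a chain whose vectors span a space $\mathcal M$ of dimension $j$ and whose diameter exceeds $\Delta_{j-1}$.

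Let $x$ be any of its points. Adding one step at a time, we find a subchain through $x$ with diameter in $(\Delta_{j-1},\Delta_{j-1}+\varep K]$. Its vectors must span $\mathcal M$. So $\mathcal M$ has a basis of integer vectors $l_1,\dots,l_j$ with
$$
|l_i|\le K,\qquad|l_i\cdot\nabla\rho(x)|\le CK(\gamma+\Delta_{j-1}).
$$
Their Gram determinant is at least $1$, so the vectors of the dual basis have length at most $K^{j-1}$. Hence the projection of $\nabla\rho(x)$ onto $\mathcal M$ has length at most $CK^j(\gamma+\Delta_{j-1})$.

If $x,x'$ are two points of the chain, then $x-x'\in\mathcal M$. By concavity,
$$
c|x-x'|^2\le(\nabla\rho(x')-\nabla\rho(x))\cdot(x-x')\le CK^j(\gamma+\Delta_{j-1})|x-x'| .
$$
Thus $\Delta_j\le CK^j(\gamma+\Delta_{j-1})$, and the lemma follows.
\end{proof}

\begin{lemma}\label{theta}
There is a function $\vartheta\in\fS(1)$, equal to $1$ on $B(x_*,\sigma)$ and supported in $B(x_*,\varep R/4)$, such that $\vartheta(x+\varep l)=\vartheta(x)$ whenever $|l|\le K$ and $|\omega_l(x)|\le2\gamma$.
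\end{lemma}

\begin{proof}
Let $\mathcal C$ be the open set consisting of $B(x_*,2\sigma)$ and all points joined to it by a chain. Let $\vartheta$ be the mollification of $\mathbf 1_{\mathcal C}$ at scale $\sigma$. The invariance of $\vartheta$ follows from \eqref{C1}.

Suppose that $x_*$ is resonant. Since $1+d(d+1)/2\le d^2$, the bound in Lemma \ref{chains} is at most $C\varep^{1/2-\delta/8}$. So a chain starting in $B(x_*,2\sigma)$ cannot leave $B(x_0,4r)$, and $\vartheta$ is supported in $B(x_*,C\varep^{1/2-\delta/8})$.

Suppose that $x_*$ is nonresonant. For $x\in B(x_*,2\sigma)$ and $0<|l|\le K$, condition \eqref{nonres} gives
$$
|\omega_l(x)|\ge c\varep^{\delta/2}-CK\gamma>C_1K\gamma .
$$
No step is possible, so $\vartheta$ is supported in the closed ball of radius $3\sigma$ about $x_*$. In both cases the radius is less than $\varep R/4$ for small $\varep$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cutoff}]
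Let $X'=\mathrm{Ad}(W)X$ and $\Theta=\mathrm{Ad}(-W)\vartheta$. For $j\ge1$, \eqref{calculus} shows that
$$
(\operatorname{ad}W)^jX,\ \ (\operatorname{ad}W)^jX'\in\fS(\kappa^{j-1}),\qquad(\operatorname{ad}W)^j\vartheta\in\fS(\kappa^j).
$$
Hence $\Theta\in\fS(1)$ and $X-\mathrm{Ad}(-W)X'\in\fS(\kappa^{J'})$. Since $\operatorname{ad}W$ is a derivation, the same bounds give
$$
[X,\Theta]-\mathrm{Ad}(-W)[X',\vartheta]\in\fS(\kappa^{J'}).
$$
Now $[X',\vartheta]=[Z,\vartheta]+[S,\vartheta]$. The symbol of $[Z,\vartheta]$ is $z_l(x)(\vartheta(x)-\vartheta(x+\varep l))$. It vanishes for $|l|\le K$, so it lies in $\fS(K^{-j})$ for every $j$. This proves (i).

The operator $\Theta$ is a linear combination of products $W^i\vartheta W^j$, and the same combination with $1$ in place of $\vartheta$ is the identity. Since $W$ is local of size $1/\gamma$, it preserves concentration. If $a$ is concentrated on $\{y_*\}$, then $(1-\vartheta)W^ja=O(\varep^\infty)$, because $\sigma/\varep\ge K$. If $a$ is concentrated on the annulus in (ii), then $\vartheta W^ja=O(\varep^\infty)$. This gives (ii). Finally, $\vartheta W^jc$ is supported in $B(y_*,R/4)$, which gives (iii).
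\end{proof}

\section{Sharpness}

\subsection{The topological condition}

We use the local Chern marker of \cite{BR}, whose integral over a finite sample is zero.

\begin{proof}[Proof of Theorem \ref{theorem-C}{\rm(a)}]
Assume that the conclusion of Theorem \ref{theorem-A} holds. Then so does that of Theorem \ref{theorem-B}. Since $H$ has $O(\varep^{-d})$ eigenvalues in $I$, the middle third of $I$ contains a point $\lambda$ at distance $\ge\varep^{d+1}$ from $\spec(H)$. Let $\pi$ be the spectral projection of $H$ onto $(-\infty,\lambda)$, and let $\pi_y=\pi(\cdot,y)$. By local regularity $\|\pi_y\|_{L^2}\le C$.

We can write $\pi=g_0(H)+g_\varep(H)$, with a fixed $g_0\in C_0^\infty(\br)$ and with $g_\varep$ as in Theorem \ref{theorem-B}. The kernel of $g_0(H)$ decays faster than any power of the distance, by the Helffer--Sj\"ostrand formula and the Combes--Thomas estimate for $H$. Hence, for every $\delta$, the function $\pi_y$ is $O(\varep^\infty)$ outside $B(y,r_\varep(\varep y)/\varep)$.

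The finite rank operator $\Xi=[\pi y_i\pi,\pi y_j\pi]$ has trace zero. It does not change when constants are added to $y_i$ and $y_j$. Therefore
\begin{equation}\label{marker}
\int_{\Omega_\varep}\Xi(y,y)\,dy=0,\qquad|\Xi(y,y)|\le2\big\|\,|\cdot-y|\,\pi_y\big\|_{L^2}^2\le C\Big(\frac{r_\varep(\varep y)}\varep\Big)^2 .
\end{equation}
Consider first the layer $d_\varep\le\varep^{-1/100}$. Take $\delta=1/4$ where the nearest boundary point is nonresonant for this $\delta$. The remaining points make up a fraction $O(\varep^{1/16})$ of the layer, and there we take $\delta=1/100$. The contribution of the layer to the integral is at most
$$
C\varep^{1-d-\frac1{100}}\big(\varep^{-\frac12}+\varep^{\frac1{16}}\varep^{-1-\frac1{50}}\big)=o(\varep^{-d}).
$$

Now let $\pi^\infty$ be the projection onto the first band of $L$, whose kernel decays exponentially. Write $\pi$ and $\pi^\infty$ as integrals of the resolvents over a contour that crosses the real axis at $\lambda$ and below both spectra. The last part of Proposition \ref{sources} shows that $\pi_y-\pi_y^\infty=O(\varep^\infty)$ when $d_\varep(y)\ge\frac12\varep^{-1/100}$. Outside the layer, $\Xi(y,y)$ therefore differs by $O(\varep^\infty)$ from the corresponding periodic function for $\pi^\infty$.

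Let $\pi(k)$ be the projection onto $e^{-ik\cdot y}\beta_k$. The mean of that periodic function is a fixed nonzero multiple of
$$
\int_{\bt^*}\operatorname{tr}\big(\pi(k)[\partial_i\pi(k),\partial_j\pi(k)]\big)\,dk,
$$
that is, of the Chern number in the $(i,j)$ plane \cite{BES}. Multiply \eqref{marker} by $\varep^d$ and let $\varep\to0$. All Chern numbers vanish, so \eqref{trivial} holds.
\end{proof}

\subsection{The exponent $1/2$}

Let $H_+$ be the Dirichlet realization of $L$ in $\{y_d>0\}$, and let $H_+(k')$ be its Floquet fibers. Their spectrum in $\cG$ is discrete, and it is simple by Lemma \ref{dimension}. Put $\mathcal Z=\{k':\lambda\in\spec H_+(k')\}$. Near $\mathcal Z$ the eigenvalue close to $\lambda$ is a smooth function $E(k')$.

\begin{thm}\label{half}
Assume \eqref{coeff} and \eqref{gap}. Suppose that for some $\lambda$ in the interior of $I$ we have $\mathcal Z\ne\emptyset$ and $\nabla E\ne0$ on $\mathcal Z$. Let $\Omega\subset\{x_d>0\}$ and $0\in\partial\Omega$. Then the conclusion of Theorem \ref{theorem-B}, and hence that of Theorem \ref{theorem-A}, is false with $r_\varep=\varep^{\frac12+\delta}$.
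\end{thm}

\begin{proof}
Suppose that it holds, with $0<\delta<1/2$, and put $R=\varep^{-1/2+\delta}$. Near the origin $\partial\Omega_\varep$ is a graph $y_d=\psi(y')$, with $\psi(0)=0$, $\nabla\psi(0)=0$ and $|\nabla^2\psi|\le C\varep$. Fix a small $\alpha>0$. As in Lemma \ref{quasimode}, there is a normalized $v$ supported in a fixed ball with $\|(H-\lambda)v\|\le\alpha/4$.

Take $O(1/\varep)$ smooth bumps of width $\varep$, supported in $[\lambda-\alpha,\lambda+\alpha]$, whose sum is $1$ on $[\lambda-\frac\alpha2,\lambda+\frac\alpha2]$. For one of them $\|g(H)v\|\ge c\varep$. By hypothesis, $g(H)v$ and $Hg(H)v$ are $O(\varep^\infty)$ outside $B(0,R+C)$. Cut off, normalize, and flatten the boundary by $y_d\mapsto y_d-\psi(y')$. We obtain $u$ supported in $B(0,3R)$ and $\lambda'$ with
$$
\|u\|=1,\qquad\|(\widetilde H-\lambda')u\|\le C\varep,\qquad|\lambda'-\lambda|\le\alpha .
$$
Here $\widetilde H$ is the flattened operator. On $B(0,4R)$ the coefficients of its form differ from those of $H_+$ by $O(\varep R^2)$. They change by $O(\varep R)$ under a fixed translation in $\bz^{d-1}$. Note that $\varep R^2\to0$.

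Choose real trigonometric polynomials $f_1,\dots,f_{d-1}$ in $k'$ with $\sum f_j\partial_jE>1$ on $\mathcal Z$. They act as finite combinations of lattice translations. Let $S=\frac12\sum(y_jf_j+f_jy_j)$. In the sense of forms, the bounds just stated give
$$
\ip{i[H_+,S]u,u}=\ip{i[\widetilde H,S]u,u}+O(\varep R^2)=O(\varep R)+O(\varep R^2)=o(1).
$$
On the other hand, $i[H_+,S]$ has the fibers $\sum f_j(k')\partial_jH_+(k')$. Since $\|(H_+-\lambda)u\|_{H^{-1}}\le\alpha+o(1)$, the function $u$ differs in $H^1$ by at most $C\alpha+o(1)$ from its projection onto the band $E$ over a fixed small neighborhood of $\mathcal Z$. The Feynman--Hellmann formula now gives
$$
\ip{i[H_+,S]u,u}\ge1-C\alpha-o(1).
$$
This is a contradiction for small $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-C}{\rm(b)}]
Let $a(s)$ be $1$-periodic and equal to $1$, except on intervals of length $\iota^2$ about the integers, where $a=\iota^3$. As $\iota\to0$, the first band $[0,b_1]$ of $-(au')'$ shrinks to $\{0\}$, while the bottom $b_2$ of the second band tends to $\pi^2$. Fix $\iota$ and smooth $a$ so that $b_2>db_1$. Then $A=\operatorname{diag}(a(y_1),\dots,a(y_d))$ satisfies \eqref{coeff}--\eqref{trivial}, with $\cG=(db_1,b_2)$.

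Let $E_0\in\cG$. The decaying Floquet solution of $-(au')'=E_0u$ has a negative multiplier, so it has a zero. Translate $a$ to put this zero at the origin. Then $E_0$ is the only eigenvalue in $(b_1,b_2)$ of the Dirichlet problem on the half-line. By separation of variables,
$$
E(k')=E_0+\sum_{j<d}e(k_j),
$$
where $e$ is the first band function in one dimension. It has a unique minimum at $0$, which is nondegenerate. So Theorem \ref{half} applies to every $\lambda$ slightly larger than $E_0$.
\end{proof}

\end{document}
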